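\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\cR}{\mathcal R}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\begin{center}
{\Large\bf A sharp piecewise geometric rigidity result\\[1mm] in arbitrary dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We extend the geometric rigidity estimate of Friesecke, James and M\"uller to deformations with jumps, in every dimension $d\ge2$ and for every exponent $1<p<\infty$. Given a crack $J$ and $\theta\in(0,\frac12]$, we partition the body by additional cuts of area at most $\theta\,\HH(J)$ in such a way that the classical estimate holds on each piece, for all deformations which jump only on $J$. There is no loss in the exponent or in the energy scaling, and the deformation is not modified. The constant is $\exp(C\log^2\theta)$, and an example shows that this rate is optimal up to the value of $C$. The same statements hold in the geometrically linear setting, where they give a piecewise Korn inequality in $GSBD^p$ with the critical exponent.
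\end{abstract}

\tableofcontents

\section{Introduction}

A map whose gradient is close to the rotations at most points should be close to a single rigid motion. For Sobolev maps on a Lipschitz domain the definitive form of this principle is due to Friesecke, James and M\"uller \cite{FJM}: the $L^p$-distance of $\nabla y$ from a suitable rotation is bounded by a multiple of $\Vert\dist(\nabla y,SO(d))\Vert_{L^p}$. Its linearization is Korn's inequality. In this article we ask what remains of these estimates if $y$ may jump on a set about which nothing is known except its area.

The question comes from the variational theory of brittle fracture \cite{FM}, where an energy bound controls precisely the elastic strain and the area of the crack. As a crack may break the body into parts, rigidity can only hold piecewise. Chambolle, Giacomini and Ponsiglione \cite{CGP} proved that a deformation without elastic energy is a rigid motion on each element of a Caccioppoli partition. For small positive energy one also has to allow for some new cuts, since a crack can create thin parts which bend at almost no cost.

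The first quantitative result is due to Friedrich and Schmidt \cite{FS}, and it was used in \cite{F-lin} to derive linearized Griffith energies. It concerns planar deformations with bounded gradient and elastic energy of order $\eps$. After a small modification of the deformation, and away from the boundary, the squared $L^2$-distance of the gradient from a piecewise constant rotation is shown to be of order $\eps^{1-\eta}$, for any $\eta>0$. The surface energy of the modification is sharply controlled in a relaxed form. Later nonlinear results in higher dimensions rely on an additional regularization, by second gradients \cite{F-non} or by the curvature of the free surface \cite{FKZ}.

More is known in the geometrically linear setting. Friedrich \cite{F-pw} proved a piecewise Korn inequality in the plane which needs no modification and bounds the gradient in $L^q$, $q<2$, by the strain in $L^2$. He left open both the critical case $q=2$ and the case $d\ge3$. Friedrich and Solombrino \cite{FSo} showed, again in the plane, that the new cuts can be made arbitrarily short if one only asks for an $L^1$-bound on the gradient. For small jump sets there are Korn and Korn-Poincar\'e inequalities outside an exceptional set, see \cite{CCF,CFI,F-small}. Their final form in all dimensions is due to Cagnetti, Chambolle and Scardia \cite{CCS}, and thin domains are treated in \cite{Har}. These results give no information inside the exceptional set, which for a large crack may be the whole body.

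The goal of this work is to prove the piecewise estimate without any of these restrictions. We treat the nonlinear and the linear case together, for all $d\ge2$ and $1<p<\infty$, with the same exponent on both sides and with arbitrarily small new cuts. The partition turns out to depend on the crack only, and not on the deformation. We also determine how the constant degenerates when the relative area $\theta$ of the new cuts tends to zero. Thin beams suggest a power of $1/\theta$, but the true rate is $\exp(C\log^2\theta)$.

The main obstacle is that two parts of the body may be connected only through many tiny gaps, and that this may happen on arbitrarily many scales. One cannot afford to cut all such connections, and a single gap transmits almost no information on the rotation. We therefore do not look for a decomposition into John domains, as is done in the plane in \cite{F-John,F-pw}. Our pieces only satisfy an isoperimetric inequality and an upper density bound for the boundary, and we show that these two properties imply rigidity.

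The paper is organized as follows. Section \ref{sec:main} contains the results and an overview of the proof, and Section \ref{sec:pre} the preliminaries. In Section \ref{sec:dec} we decompose subsets of a lattice into regular pieces. Sections \ref{sec:loc} and \ref{sec:reg} establish rigidity on such pieces. In Section \ref{sec:proof} we pass to the continuum, and in Section \ref{sec:opt} we show that the constant is optimal.

\section{The main result and overview of the proof}\label{sec:main}

\subsection{The main setting}

Throughout, $d\ge2$, $1<p<\infty$, and $\Omega\subset\R^d$ is open, bounded and connected with Lipschitz boundary. We write $GSBV^p(\Omega)$ for the space of $y\in GSBV(\Omega;\R^d)$ with $\nabla y\in L^p$ and $\HH(J_y)<\infty$, where $J_y$ is the jump set \cite{AFP}. Likewise, $GSBD^p(\Omega)$ consists of the $u\in GSBD(\Omega)$ with $e(u)\in L^p$ and $\HH(J_u)<\infty$, see \cite{DM}. Such $u$ have an approximate gradient $\nabla u$ a.e.\ \cite{CCS}, whose symmetric part is $e(u)$. The two spaces contain $SBV^p$ and $SBD^p$, respectively, and $GSBV^p\subset GSBD^p$.

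A \emph{Caccioppoli partition} of $\Omega$ is an at most countable partition $(P_j)_j$ into sets of positive measure whose perimeters have a finite sum. By $\partial^*P_j$ we denote the essential boundary.

\subsection{Rigidity estimates}

\begin{theorem}\label{th:main}
There is a constant $C=C(\Omega,p)$ with the following property. For each $\theta\in(0,\frac12]$ and each Borel set $J\subset\Omega$ with $\HH(J)<\infty$ there is a Caccioppoli partition $(P_j)_j$ of $\Omega$ with
\begin{equation}\label{eq:cut}
\sum\nolimits_j\HH\big((\partial^*P_j\cap\Omega)\setminus J\big)\le\theta\,\HH(J)
\end{equation}
such that for every $y\in GSBV^p(\Omega)$ with $\HH(J_y\setminus J)=0$ and every $j$ there are $R_j\in SO(d)$ and $c_j\in\R^d$ satisfying
\begin{equation}\label{eq:main}
\begin{split}
\Vert\nabla y-R_j\Vert_{L^p(P_j)}&+|P_j|^{-1/d}\Vert y-(R_j\cdot+c_j)\Vert_{L^p(P_j)}\\
&\le\exp(C\log^2\theta)\,\Vert\dist(\nabla y,SO(d))\Vert_{L^p(P_j)}.
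\end{split}
\end{equation}
\end{theorem}

For $J=\emptyset$ the partition is trivial and we recover the estimate of \cite{FJM}. In the setting of \cite{FS} we obtain the following.

\begin{corollary}\label{cor:FS}
Let $M\ge1$, $\rho\in(0,\frac12]$ and $\eps>0$. Let $y\in GSBV^2(\Omega)$ satisfy $\HH(J_y)\le M$ and $\int_\Omega\dist^2(\nabla y,SO(d))\le M\eps$. Then there are a Caccioppoli partition of $\Omega$ with $\sum_j\HH(\partial^*P_j\cap\Omega)\le2\HH(J_y)+\rho$ and rigid motions such that $u=y-\sum_j(R_j\cdot+c_j)\chi_{P_j}$ satisfies
$$\HH(J_u\setminus J_y)\le\rho,\qquad \Vert u\Vert^2_{L^2(\Omega)}+\Vert\nabla u\Vert^2_{L^2(\Omega)}\le\hat C\eps,\qquad \hat C=\hat C(\Omega,M,\rho).$$
\end{corollary}

Thus, if countably many pieces are admitted, the estimates of \cite[Theorem 2.1]{FS} hold with $\eta=0$, for the unmodified deformation and the unrelaxed surface energy, up to the boundary, without a bound on $\nabla y$ and in any dimension. We also get a nonlinear counterpart of the Korn inequality of \cite{CCS}.

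\begin{corollary}\label{cor:small}
For $y\in GSBV^p(\Omega)$ and $\theta\in(0,\frac12]$ there are $R\in SO(d)$ and $\omega\subset\Omega$ with $\HH(\partial^*\omega\cap\Omega)\le(1+\theta)\HH(J_y)$ and $|\omega|\le C\HH(J_y)^{d/(d-1)}$ such that
$$\Vert\nabla y-R\Vert_{L^p(\Omega\setminus\omega)}\le\exp(C\log^2\theta)\Vert\dist(\nabla y,SO(d))\Vert_{L^p(\Omega\setminus\omega)}.$$
\end{corollary}

\subsection{A piecewise Korn inequality}

\begin{theorem}\label{th:lin}
The partition in Theorem \ref{th:main} can be chosen such that, in addition, for every $u\in GSBD^p(\Omega)$ with $\HH(J_u\setminus J)=0$ and every $j$ there are $A_j\in\R^{d\times d}_{\rm skew}$ and $c_j\in\R^d$ with
$$\Vert\nabla u-A_j\Vert_{L^p(P_j)}+|P_j|^{-1/d}\Vert u-(A_j\cdot+c_j)\Vert_{L^p(P_j)}\le\exp(C\log^2\theta)\Vert e(u)\Vert_{L^p(P_j)}.$$
\end{theorem}

This settles the two questions from \cite{F-pw} mentioned above.

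\subsection{The dependence on $\theta$}

The constant cannot be improved, even if the partition may depend on the function and the estimate is only required after summation over the pieces.

\begin{theorem}\label{th:opt}
There are $c,\theta_0>0$, depending on $\Omega$ and $p$, such that for each $\theta\in(0,\theta_0)$ there is $y\in SBV(\Omega;\R^d)$, with $y$ and $\nabla y$ bounded and $\HH(J_y)<\infty$, for which
$$\Big(\sum\nolimits_j\Vert\nabla y-R_j\Vert^p_{L^p(P_j)}\Big)^{1/p}>\exp(c\log^2\theta)\,\Vert\dist(\nabla y,SO(d))\Vert_{L^p(\Omega)}$$
for every Caccioppoli partition satisfying \eqref{eq:cut} with $J=J_y$ and all matrices $R_j$. The same holds with $\R^{d\times d}_{\rm skew}$ in place of $SO(d)$.
\end{theorem}

\begin{rem}
(i) For $p=1$ the estimates fail already if $J=\emptyset$, see \cite{Orn,CFM}.

(ii) We do not determine the best factor in front of $\log^2\theta$. The constant $C$ comes from a compactness argument and is not explicit.
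\end{rem}

\subsection{Overview of the proof}

We discard the cubes of a fine grid which contain much of the crack, a device familiar from density results such as \cite{Cha}. What remains is a finite subset of $\Z^d$ with a rigid motion attached to each point. A minimization problem splits this set, at small cost, into \emph{regular} pieces, which satisfy an isoperimetric inequality and have a boundary of bounded density (Lemma \ref{lem:dec}).

The core of the proof is Lemma \ref{lem:sep}. Suppose that a configuration is close to a piecewise rigid one whose interfaces have bounded, but possibly large, area. We show that regions with very different rotations can then be separated by a small cut. The reason is that two different rigid motions are close only near a subspace of codimension two. After thin tubes around such subspaces have been removed, closeness at one point implies closeness on a whole cube. This allows us to compare rigid motions along a path crossing $n$ interfaces by a recursion of depth $\log_2n$, with a polynomial loss at each level. The rate $\exp(C\log^2\theta)$ arises in this way. On a regular set small cuts are impossible, and a good-$\lambda$ argument gives an $L^r$-estimate (Proposition \ref{prop:rig}).

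It remains to produce the piecewise rigid approximation. We obtain it from the very estimate that we want to prove, whose constant is finite on sets of bounded cardinality. A compactness argument based on \cite{CGP} improves the approximation by an arbitrarily small factor (Lemma \ref{lem:gain}), so that the unknown constant can be absorbed.

\section{Preliminaries}\label{sec:pre}

From now on $\cR$ denotes either $SO(d)$ (the nonlinear case) or $\R^{d\times d}_{\rm skew}$ (the linear case). A \emph{rigid motion} is an affine map with gradient in $\cR$. Matrices carry the Frobenius norm, and we set $\gamma=\frac{d-1}d$. The constants $c,C>0$ depend only on $d$ and the exponents involved, and in Sections \ref{sec:proof} and \ref{sec:opt} also on $\Omega$.

The nonzero singular values of a skew matrix, and those of $R-\Id$ for $R\in SO(d)$, come in pairs. Hence for $R,R'\in\cR$ there is an orthogonal projection $\Pi$ of rank two with
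\begin{equation}\label{eq:rank}
|(R-R')\xi|\ge c\,|R-R'|\,|\Pi\xi|\qquad\text{for all }\xi\in\R^d.
\end{equation}

\subsection{Known rigidity results}

Besides the compactness theorem in $SBV$ \cite[Theorems 4.7, 4.8]{AFP} we use three results. In each of them $Q\subset\R^d$ is an open cube, and the constants do not depend on its size.

\begin{theorem}[Korn's inequality; \cite{FJM}, \cite{CS}]\label{th:FJM}
Let $1<s<\infty$. For $v\in W^{1,s}(Q;\R^d)$ there is $R\in\cR$ with $\Vert\nabla v-R\Vert_{L^s(Q)}\le C\Vert\dist(\nabla v,\cR)\Vert_{L^s(Q)}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{CCS}}]\label{th:CCS}
Let $1<s<\infty$. For $u\in GSBD^s(Q)$ there are $\omega\subset Q$ with $|\omega|\le C\HH(J_u)^{1/\gamma}$ and $v\in W^{1,s}(Q;\R^d)$ such that $v=u$ on $Q\setminus\omega$ and $\Vert e(v)\Vert_{L^s(Q)}\le C\Vert e(u)\Vert_{L^s(Q)}$.
\end{theorem}

If here $|\omega|\le\frac12|Q|$, then $\nabla v=\nabla u$ on half of $Q$, and Korn's inequality gives
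\begin{equation}\label{eq:full}
\Vert\nabla v\Vert_{L^s(Q)}\le C\Vert\nabla u\Vert_{L^s(Q)}.
\end{equation}

\begin{theorem}[{\cite[Theorems 1.1, A.1]{CGP}}]\label{th:CGP}
Let $w\in SBV(Q;\R^d)$ with $\HH(J_w)<\infty$ and $\nabla w\in\cR$ a.e. Then $w$ is a rigid motion on each element of a Caccioppoli partition $(Y_i)_i$ of $Q$.
\end{theorem}

After uniting elements with the same rigid motion, all interfaces lie in $J_w$ up to a null set by \eqref{eq:rank}. Thus we may assume $\sum_i\Per(Y_i;Q)\le2\HH(J_w)$.

\subsection{Sets and configurations on the lattice}

We regard $\Z^d$ as a graph with nearest neighbor edges and measure distances in the maximum norm. For finite $U\subset\Z^d$ let $|U|$ be the cardinality and $\partial U$ the set of edges with exactly one endpoint in $U$. For $E\subset U$ let $\partial_UE$ be the set of edges between $E$ and $U\setminus E$. The isoperimetric inequality gives $|U|^\gamma\le|\partial U|$. For a map $S$ on $U$, $\cut(S)$ is the number of edges in $U$ at whose endpoints $S$ takes different values. We use the same notation for partitions. A \emph{lattice cube} $Q$ of side $\ell$ is a translate of $\{1,\dots,\ell\}^d$. The concentric cube of side $\ell+2j$ is denoted by $Q^{(j)}$, and $3Q=Q^{(\ell)}$.

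The following is a discrete form of the coarea argument behind piecewise Poincar\'e inequalities, cf.\ \cite[Theorem 2.3]{F-pw}.

\begin{lemma}\label{lem:round}
Let $b:U\to\R^d$, $t>0$, and let $\Gamma$ be a set of edges in $U$. There is $\bar b:U\to\R^d$ with $|b-\bar b|\le Ct$ which is nonconstant on at most $Ct^{-1}\sum_{zz'\in\Gamma}|b(z)-b(z')|$ edges of $\Gamma$.
\end{lemma}

\begin{proof}
Round $b$ to the grid $\xi+t\Z^d$ and average over $\xi\in[0,t)^d$.
\end{proof}

For an affine map $b$ we set $\Vert b\Vert_x=|b(x)|+|\nabla b|$. A \emph{configuration} on $U$ is a family $(a_z)_{z\in U}$ of rigid motions together with a function $f:U\to[0,\infty)$ such that
$$\Vert a_z-a_{z'}\Vert_z\le f(z)\qquad\text{for all neighbors }z,z'\in U.$$
Its restriction to a subset is again a configuration. We always write $R_z=\nabla a_z$ and $y_z=a_z(z)$. Then for neighbors $z,z'$
\begin{equation}\label{eq:edge}
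|R_z-R_{z'}|\le f(z),\qquad|y_{z'}-y_z-R_z(z'-z)|\le f(z').
\end{equation}

\section{Decomposition of sets}\label{sec:dec}

Let $K\ge1$. A finite set $P\subset\Z^d$ is called \emph{$K$-regular} if
\begin{itemize}
\item[(R1)] for each lattice cube $Q$ of side $\ell$, at most $K\ell^{d-1}$ edges of $\partial P$ have their inner endpoint in $Q$;
\item[(R2)] $\min\{|E|,|P\setminus E|\}^\gamma\le K|\partial_PE|$ for all $E\subset P$.
\end{itemize}
In particular, $P$ is connected and $|\partial(P\cap Q)|\le(K+2d)\ell^{d-1}$. By (R2) we have $|E|\le K|P|^{1/d}|\partial_PE|$ if $|E|\le\frac12|P|$. Apply this to the superlevel sets of $(b-m)_\pm^p$, where $m$ is a median of $b:P\to\R$, and use H\"older's inequality. This gives the Poincar\'e inequality
\begin{equation}\label{eq:poinc}
\Vert b-m\Vert_{\ell^p(P)}\le CK|P|^{1/d}\Big(\sum\nolimits_{\text{edges }zz'\text{ in }P}|b(z)-b(z')|^p\Big)^{1/p}.
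\end{equation}

\begin{lemma}\label{lem:growth}
Let $P$ be $K$-regular, $X\subset P$ and $j\ge1$, and let $Q$ be a lattice cube meeting $X$. Suppose that at most $|X\cap Q|^\gamma/(2K)$ edges of $\partial_PX$ lie in $Q^{(j)}$. Then $|X\cap Q^{(j)}|>\min\{\frac12|P|,c(j/K)^d\}$. In particular, $\diam P\le CK|P|^{1/d}$.
\end{lemma}

\begin{proof}
Let $v_i=|X\cap Q^{(i)}|$ and assume $v_j\le\frac12|P|$. For $i<j$, an edge of $\partial_P(X\cap Q^{(i)})$ either belongs to $\partial_PX$ or ends in $X\cap Q^{(i+1)}\setminus Q^{(i)}$, and each point of the latter set is the end of at most one such edge. Thus (R2) gives $v_i^\gamma\le\frac12v_i^\gamma+K(v_{i+1}-v_i)$. Hence $v_{i+1}^{1/d}\ge v_i^{1/d}+c/K$, and the first claim follows. Taking $X=P$ and a single point for $Q$, we see that each point of $P$ has more than half of $P$ within distance $CK|P|^{1/d}$. This bounds the diameter.
\end{proof}

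Cutting a graph along sparse cuts is the idea behind expander decompositions, see e.g.\ \cite{KVV}. For general graphs one loses a logarithm of the size. Here the isoperimetric inequality prevents this.

\begin{lemma}\label{lem:dec}
Let $V$ be $K_V$-regular, $U\subset V$ and $\theta\in(0,1]$. Then $U$ has a partition $\mathcal P$ into $CK_V/\theta$-regular sets with $\cut(\mathcal P)\le\theta|\partial_VU|$.
\end{lemma}

\begin{proof}
Let $L=C_*K_V/\theta$ with a large dimensional constant $C_*$.

(I) We first achieve (R1). For $W\subset V$ let $\beta(W,Q)$ be the number of edges of $\partial_VW$ whose endpoint in $W$ lies in $Q$. Start with $W=U$. As long as there is a lattice cube with $\beta(W,Q)>L\ell^{d-1}$, choose one with minimal side $\ell$, split off $W\cap Q$, and replace $W$ by $W\setminus Q$. Such a step cuts at most $2d\ell^{d-1}$ edges and decreases $|\partial_VW|$ by at least $(L-2d)\ell^{d-1}$. So the process stops after cutting $N_1\le4dL^{-1}|\partial_VU|$ edges in total.

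The final $W$ satisfies (R1) with constant $L+K_V$. Consider a set $W\cap Q$ which was split off. By minimality, $\beta(W,Q')\le L\ell'^{\,d-1}$ for all cubes $Q'$ of side $\ell'<\ell$. As $L\ge2d$, we have $\ell\ge2$, and covering $Q$ by $2^d$ cubes of side $\ell-1$ gives $\beta(W,Q)\le2^dL\ell^{d-1}$. The edges of $\partial(W\cap Q)$ not counted by $\beta(W,Q)$ lie in $\partial Q\cup\partial V$. Hence all sets produced satisfy (R1) with constant $CL$.

(II) For each set $W$ produced in (I) choose a partition $\mathcal P_W$ of $W$ minimizing
$$L\cut(\mathcal P_W)-\sum\nolimits_{P\in\mathcal P_W}|P|^\gamma.$$
Splitting an element $P$ into $E$ and $P\setminus E$ shows
$$L|\partial_PE|\ge|E|^\gamma+|P\setminus E|^\gamma-|P|^\gamma\ge(2-2^\gamma)\min\{|E|,|P\setminus E|\}^\gamma,$$
which is (R2). Given a lattice cube $Q$ of side $\ell$, let $N_Q$ be the number of edges in $Q$ cut by $\mathcal P_W$. We compare with the partition formed by $W\cap Q$ and the sets $P\setminus Q$. Since $|P|^\gamma\le|P\setminus Q|^\gamma+|\partial(P\cap Q)|$, we get
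$$LN_Q\le2dL\ell^{d-1}+\sum\nolimits_P|\partial(P\cap Q)|=2dL\ell^{d-1}+2N_Q+|\partial(W\cap Q)|.$$
Thus $N_Q\le C\ell^{d-1}$, and each $P$ satisfies (R1) with constant $CL$.

(III) Let $\mathcal P$ be the union of all $\mathcal P_W$, let $P_0$ be a largest element, and let $N_2=\sum_W\cut(\mathcal P_W)$. We compare each $\mathcal P_W$ with the trivial partition and use (R2) for $V$:
$$LN_2\le\sum_{P\in\mathcal P}|P|^\gamma-\sum_W|W|^\gamma\le\sum_{P\ne P_0}|P|^\gamma\le K_V\big(|\partial_VU|+2N_1+2N_2\big).$$
For $C_*$ large this gives $\cut(\mathcal P)=N_1+N_2\le\theta|\partial_VU|$.
\end{proof}

Lattice cubes are regular with a dimensional constant. Taking $\theta=1$ and a large cube for $V$, we obtain a constant $K_0=K_0(d)\ge2$ with the following property.

\begin{corollary}\label{cor:dec}
Each finite $U\subset\Z^d$ has a partition $\mathcal E$ into $K_0$-regular sets with $\cut(\mathcal E)\le|\partial U|$ and $\sum_{E\in\mathcal E}|E|^\gamma\le3|\partial U|$.
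\end{corollary}

\section{A local rigidity estimate}\label{sec:loc}

Let $Q$ be a lattice cube of side $\ell$. We call a configuration on $U\subset Q$ \emph{$(K,\delta)$-approximable in $Q$} if $|\partial U|\le K\ell^{d-1}$ and there is $S:U\to\cR$ with
\begin{equation}\label{eq:approx}
\cut(S)\le K\ell^{d-1},\qquad\sum\nolimits_{z\in U}\big(|R_z-S_z|+f(z)\big)\le\delta\ell^d.
\end{equation}

\subsection{Separation of different rotations}

\begin{lemma}\label{lem:sep}
Let $K\ge2$, $\sigma\in(0,\frac12]$ and $\delta>0$, and let a configuration on $U$ be $(K,\delta)$-approximable in $Q$. Then there is $\omega\subset U$ with $|\omega|\le\sigma\ell^d$ such that for each $A\subset U$ we find a set $X$ with
$$A\setminus\omega\subset X\subset U,\qquad|\partial_UX|\le\sigma\ell^{d-1},$$
$$\min_{z'\in A}|R_z-R_{z'}|\le T\delta\quad\text{for all }z\in X\setminus\omega,\qquad\text{where }T=\exp\big(C\log^2(K/\sigma)\big).$$
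\end{lemma}

\begin{proof}
Fix $n=2^{m_*}$, $m_*\in\mathbb N$, with $C_*K/\sigma\le n\le2C_*K/\sigma$. The large dimensional constant $C_*$ is chosen in (IV), and the other constants in (I)--(III) do not depend on it.

(I) \emph{Pieces.} Let $b_z=y_z-S_zz$. On edges with $S_z=S_{z'}$ we have $|b_z-b_{z'}|\le|R_z-S_z|+f(z')$ by \eqref{eq:edge}. Apply Lemma \ref{lem:round} to these edges with $t=\delta\ell$ and set $\bar a_z(x)=S_zx+\bar b_z$. Then $\cut(\bar a)\le CK\ell^{d-1}$ and $|\bar a_z(z)-y_z|\le C\delta\ell$. We apply Corollary \ref{cor:dec} to each level set of $\bar a$. This gives a partition $\mathcal E$ of $U$ into $K_0$-regular \emph{pieces} $E$, on each of which $\bar a_z$ is a fixed rigid motion $a_E$. With $s(E)=|E|^{1/d}$ we have
\begin{equation}\label{eq:pieces}
\cut(\mathcal E)+\sum\nolimits_{E\in\mathcal E}s(E)^{d-1}\le CK\ell^{d-1},\qquad\diam E\le Cs(E).
\end{equation}
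The set $\omega_0=\{z\in U:|R_z-S_z|+f(z)>n\delta\ell\}$ has at most $\ell^{d-1}/n$ points. If $z\in E$ and $z'\in E'$ are neighbors outside $\omega_0$, comparison with $a_z$ and $a_{z'}$ gives
\begin{equation}\label{eq:cross}
\Vert a_E-a_{E'}\Vert_z\le\tau_0:=Cn\delta\ell.
\end{equation}

A \emph{path} is a finite sequence of successive neighbors in $U$, and a \emph{crossing} is a step between two different pieces. A path with $k$ crossings visits pieces $E_0,\dots,E_k$ in this order, possibly with repetitions. We call this list its \emph{itinerary}. Let $B_E$ be a lattice cube centered at a point of $E$ with radius $\varrho_E=\lceil C_1ns(E)\rceil$. By \eqref{eq:pieces} we can fix $C_1\ge1$ such that $B_E$ contains every path which starts in $E$, has at most $n$ crossings and, apart from its last point, visits only pieces $E'$ with $s(E')\le s(E)$.

(II) \emph{Removal of tubes.} Call $(E,E')$ a \emph{close pair} if $s(E')\ge s(E)$ and $E'$ meets $B_E$. By Lemma \ref{lem:growth} such an $E'$ has at least $c\,s(E)^d$ points in $3B_E$. Hence each $E$ is the first entry of at most $Cn^d$ close pairs.

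Let $H=n^{2d+1}$ and $\tau_{m+1}=Hn\tau_m$. For a close pair and $0\le m\le m_*$ put $b=a_E-a_{E'}$ and $Z=\{x\in B_E:\Vert b\Vert_x\le n\tau_m\}$. Suppose that $Z\neq\emptyset$ and $\max_{x\in B_E}\Vert b\Vert_x>\tau_{m+1}$. Then $|\nabla b|\le n\tau_m$ and $\tau_{m+1}\le n\tau_m+C\varrho_E|\nabla b|$, so that $w=n\tau_m/|\nabla b|$ satisfies
$$1\le w\le C\varrho_E/H.$$
By \eqref{eq:rank}, $Z$ lies in a box with two sides of length $Cw$ and $d-2$ sides of length $C\varrho_E$. It is therefore covered by $C(\varrho_E/w)^{d-2}$ lattice cubes of side $\lceil w\rceil$. Their union $Z^*$ satisfies $|\partial Z^*|\le Cw\varrho_E^{d-2}\le C\varrho_E^{d-1}/H$.

Let $\omega_1\subset\Z^d$ be the union of $\omega_0$ and all these sets $Z^*$. By \eqref{eq:pieces},
\begin{equation}\label{eq:omega}
|\partial\omega_1|\le2d\,\ell^{d-1}/n+C(m_*+1)\,n^{2d-1}H^{-1}K\ell^{d-1}\le CK\ell^{d-1}/n.
\end{equation}
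By construction, for all close pairs and $0\le m\le m_*$,
\begin{equation}\label{eq:upgrade}
\begin{split}
&\Vert a_E-a_{E'}\Vert_x\le n\tau_m\ \text{ for some }x\in B_E\setminus\omega_1\\
&\qquad\Longrightarrow\quad\Vert a_E-a_{E'}\Vert_x\le\tau_{m+1}\ \text{ for all }x\in B_E.
\end{split}
\end{equation}

(III) \emph{Comparison along paths.} Let $0\le m\le m_*$. Consider a path in $U\setminus\omega_1$ with itinerary $E_0,\dots,E_k$, where $1\le k\le2^m$ and $s(E_i)\le s(E_0)\le s(E_k)$ for all $0\le i<k$. We claim that
\begin{equation}\label{eq:claim}
\Vert a_{E_0}-a_{E_k}\Vert_x\le\tau_{m+1}\qquad\text{for all }x\in B_{E_0}.
\end{equation}
Note that $(E_0,E_k)$ is a close pair. For $k=1$ the claim follows from \eqref{eq:cross} and \eqref{eq:upgrade}, and this covers $m=0$.

Let $k\ge2$ and assume the claim for $m-1$. Let $i_0=\lfloor k/2\rfloor$ and let $x$ be a point of the path in its stretch with index $i_0$. As long as $i_t<k$, let $i_{t+1}$ be the first index after $i_t$ with $s(E_{i_{t+1}})\ge s(E_{i_t})$. It exists because $E_k$ is at least as large as all other pieces of the itinerary. The part of the path from index $i_t$ to index $i_{t+1}$ has at most $2^{m-1}$ crossings and satisfies the hypothesis of the claim. Moreover, no piece with index between $i_0$ and $i_t$ is larger than $E_{i_t}$, whence $x\in B_{E_{i_t}}$. Therefore
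$$\Vert a_{E_{i_t}}-a_{E_{i_{t+1}}}\Vert_x\le\tau_m.$$
The same argument applies to the reversed path from index $i_0$ to index $0$, as $E_0$ is at least as large as all intermediate pieces. Summing at most $k\le n$ terms we get $\Vert a_{E_0}-a_{E_k}\Vert_x\le n\tau_m$. Since $x\in B_{E_0}\setminus\omega_1$, \eqref{eq:upgrade} yields \eqref{eq:claim}.

(IV) \emph{Conclusion.} Call a piece \emph{large} if $s(E)\ge\ell/n$. Let $\omega$ consist of $\omega_1\cap U$, the pieces which are not large, and the points with $|R_z-S_z|>n\delta$. By \eqref{eq:omega}, the isoperimetric inequality, \eqref{eq:pieces} and \eqref{eq:approx},
$$|\omega|\le\big((CK/n)^{1/\gamma}+CK/n+1/n\big)\ell^d\le\sigma\ell^d$$
for $C_*$ large. Suppose that $z,z'\in U\setminus\omega$ are joined by a path in $U\setminus\omega_1$ with at most $n$ crossings. For two consecutive large pieces $E,E'$ in its itinerary, \eqref{eq:claim} shows $|a_E-a_{E'}|\le\tau_{m_*+1}$ on a cube of radius at least $\ell$. Thus $|\nabla a_E-\nabla a_{E'}|\le C\tau_{m_*+1}/\ell$. Since $m_*=\log_2n$, we obtain
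$$|R_z-R_{z'}|\le2n\delta+Cn\tau_{m_*+1}/\ell\le Cn^{2+(2d+2)(m_*+1)}\delta\le T\delta.$$

We finish by a region growing argument as in \cite{LR}. Let $X_i$ be the set of points which can be reached from $A\setminus\omega$ by a path in $U\setminus\omega_1$ with at most $i$ crossings. An edge of $\partial_UX_i$ either belongs to $\partial\omega_1$ or is a crossing from $X_i$ to $X_{i+1}\setminus X_i$. Each edge is of the second kind for at most one $i$. Hence for some $0\le i<n$ we have $|\partial_UX_i|\le|\partial\omega_1|+\cut(\mathcal E)/n\le\sigma\ell^{d-1}$, again for $C_*$ large. We set $X=X_i$.
\end{proof}

\subsection{Estimates for the derivatives}

Fix $1<q<\infty$. For a configuration on $P$ and a lattice cube $Q$ we set
$$\langle f\rangle_Q=\Big(\frac1{|Q|}\sum\nolimits_{z\in P\cap Q}f(z)^q\Big)^{1/q},\qquad Mf(z)=\sup_{Q\ni z}\langle f\rangle_Q.$$

\begin{proposition}\label{prop:rig}
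Let $1\le r<\infty$, $K\ge2$ and $D\ge1$. Let a configuration on a $K$-regular set $P$ be given whose restriction to $P\cap Q$ is $(K,D\langle f\rangle_Q)$-approximable in $Q$ for every lattice cube $Q$. Then there is $R_*\in\cR$ with
$$\Vert R-R_*\Vert_{\ell^r(P)}\le\exp(C\log^2K)\,D\,\Vert Mf\Vert_{\ell^r(P)},\qquad C=C(d,r).$$
\end{proposition}

\begin{proof}
We may assume $f\not\equiv0$, since otherwise $R$ is constant. Let $c_K=cK^{-d}$ with a small dimensional $c$, and $\kappa=2^{-r-1}18^{-d}c_K$. We use Lemma \ref{lem:sep} with $\sigma=K^{-C'}$, where $C'=C'(d,r)$ is large. Then $T\le\exp(C\log^2K)$, and we may assume $T\ge1/\sigma$.

(I) \emph{Choice of $R_*$.} By Lemma \ref{lem:growth}, $P$ lies in a cube $Q_0$ of side $\ell_0\le CK|P|^{1/d}$. Let $\delta_0=D\langle f\rangle_{Q_0}$ and let $S$ be as in \eqref{eq:approx}. The level sets $E$ of $S$ satisfy $\sum|E|^\gamma\le3K\ell_0^{d-1}$ and $\sum|E|=|P|$. So one of them has $|E|\ge K^{-C_2}\ell_0^d$ with $C_2=C_2(d)$. Let $R_*$ be the value of $S$ on this set, and put $g(z)=|R_z-R_*|$ for $z\in P$. By \eqref{eq:approx} the set $A=\{z\in E:g(z)\le2K^{C_2}\delta_0\}$ contains at least half of $E$.

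Let $\omega$ and $X$ be given by Lemma \ref{lem:sep}. Then $|X|\ge(\frac12K^{-C_2}-\sigma)\ell_0^d$, while (R2) gives $\min\{|X|,|P\setminus X|\}\le(K\sigma)^{1/\gamma}\ell_0^d$. For $C'$ large the minimum must be $|P\setminus X|$, and $|P\setminus X|+|\omega|\le\kappa|P|$. Consequently,
\begin{equation}\label{eq:top}
|\{g>2T\delta_0\}|\le\kappa|P|.
\end{equation}

(II) \emph{Growth of level sets.} Let $\lambda>0$ and let $Q$ be a cube of side $\ell$ with $|Q|\le|P|$. We claim that
\begin{equation}\label{eq:grow}
\begin{split}
&|Q\cap\{g>2\lambda\}|>\kappa|Q|\ \text{ and }\ TD\langle f\rangle_{3Q}\le\lambda\\
&\qquad\Longrightarrow\quad|3Q\cap\{g>\lambda\}|\ge c_K|Q|.
\end{split}
\end{equation}
Apply Lemma \ref{lem:sep} to $U=P\cap3Q$ with $\delta=\lambda/T$ and $A=Q\cap\{g>2\lambda\}$. For $C'$ large we have $|X\cap Q|\ge\frac12\kappa\ell^d$ and $|\partial_UX|\le\sigma(3\ell)^{d-1}\le|X\cap Q|^\gamma/(2K)$. Lemma \ref{lem:growth} with $j=\ell$ gives $|X|\ge2c_K\ell^d$. As $g>\lambda$ on $X\setminus\omega$ and $|\omega|\le\sigma(3\ell)^d\le c_K\ell^d$, the claim follows.

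(III) \emph{A good-$\lambda$ inequality} (cf.\ \cite{CP}). Let $A_\lambda=\{g>2\lambda\}\cap\{TD\,Mf\le\lambda\}$ and suppose $A_\lambda\neq\emptyset$. Then $T\delta_0\le\lambda$, so $|A_\lambda|\le\kappa|P|$ by \eqref{eq:top}. Consider the maximal dyadic lattice cubes $Q$ with $|A_\lambda\cap Q|>\kappa|Q|$. They are disjoint, cover $A_\lambda$, and satisfy $|A_\lambda\cap Q|\le2^d\kappa|Q|$ and $|Q|\le|P|$. Each contains a point of $A_\lambda$, so \eqref{eq:grow} applies to it. By Vitali's lemma there is a subfamily for which the cubes $3Q$ are disjoint and the cubes $9Q$ cover the whole family. Thus
$$|A_\lambda|\le18^d\kappa c_K^{-1}|\{g>\lambda\}|=2^{-r-1}|\{g>\lambda\}|.$$
Integration against $r\lambda^{r-1}d\lambda$ gives
$$2^{-r}\Vert g\Vert^r_{\ell^r(P)}\le2^{-r-1}\Vert g\Vert^r_{\ell^r(P)}+(TD)^r\Vert Mf\Vert^r_{\ell^r(P)},$$
and the assertion follows.
\end{proof}

\section{Rigidity on regular sets}\label{sec:reg}

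We now remove the approximability assumption. We write $[g]_{r,E}=|E|^{-1/r}\Vert g\Vert_{\ell^r(E)}$.

\subsection{Step 1: An improved approximation}

In the next lemma it is essential that $K_1$ does not depend on $\epsilon$.

\begin{lemma}\label{lem:gain}
Let $1<r<\infty$. There is $K_1=K_1(d)$, and for each $\epsilon>0$ there is $C_\epsilon$, with the following property. For every configuration on a $K_0$-regular set $E$ and every $R_*\in\cR$ there is $S:E\to\cR$ with $\cut(S)\le K_1|E|^\gamma$ and
$$[R-S]_{1,E}\le\epsilon\,[R-R_*]_{r,E}+C_\epsilon[f]_{r,E}.$$
\end{lemma}

\begin{proof}
The constant $K_1$ is fixed at the end. Suppose that for some $\epsilon$ and each $n$ the assertion with $C_\epsilon=n$ fails for a configuration on a set $E_n$. We omit the index $n$ where possible. After composing with a rotation or subtracting a skew linear map we have $R_*=I_0$, where $I_0=\Id$ in the nonlinear and $I_0=0$ in the linear case. Let $\alpha_n=[R-I_0]_{r,E_n}$. Testing with $S\equiv I_0$ shows $\alpha_n>n[f]_{r,E_n}$. As $E_n$ is connected, $|R_z-R_{z'}|\le|E_n|\,[f]_{r,E_n}$ for all $z,z'\in E_n$, and testing with $S\equiv R_{z'}$ shows $|E_n|>n$. Thus $h=h_n=|E_n|^{-1/d}\to0$. Set $\cR_n=(\cR-I_0)/\alpha_n$ and note that $0\in\cR_n$.

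(I) \emph{Interpolation.} Let $u(z)=(y_z-I_0z)/\alpha_n$ and $G(z)=(R_z-I_0)/\alpha_n$, so that $[G]_{r,E_n}=1$. By \eqref{eq:edge} and Lemma \ref{lem:round} there is $\bar u$ with $|u-\bar u|\le C/h$ and $\cut(\bar u)\le Ch^{1-d}$. By (R1) and Lemma \ref{lem:growth} also $|\partial E_n|\le Ch^{1-d}$. Call a cell $z+[0,1]^d$ \emph{intact} if all its vertices lie in $E_n$ and $\bar u$ is constant on them. At most $Ch^{1-d}$ cells have a vertex in $E_n$ without being intact.

Let $\tilde w$ be the multilinear interpolation of $u-\bar u$ on the intact cells, and $\tilde w=0$ elsewhere. Set $w_n(x)=h\tilde w(x/h)$. Let $G_n=G(z)$ on $h(z+[0,1)^d)$ for $z\in E_n$, and $G_n=0$ elsewhere. After a translation all these cells lie well inside a fixed cube $\Omega_0$. Then $w_n\in SBV(\Omega_0;\R^d)$ with
\begin{equation}\label{eq:wn}
\Vert w_n\Vert_\infty+\HH(J_{w_n})\le C(d).
\end{equation}
By \eqref{eq:edge} the $L^r$-norm of $\nabla w_n-G_n$ over the rescaled intact cells is at most $C[f]_{r,E_n}/\alpha_n\le C/n$. Outside these cells $\nabla w_n=0$, and $G_n\neq0$ only on a set of measure $Ch$. Hence
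\begin{equation}\label{eq:wn2}
\Vert\nabla w_n\Vert_{L^r}\le C,\qquad\Vert\dist(\nabla w_n,\cR_n)\Vert_{L^r}\to0,\qquad\Vert\nabla w_n-G_n\Vert_{L^1}\to0.
\end{equation}

(II) \emph{Strong compactness.} Fix $1<s<r$ and divide $\Omega_0$ into cubes $Q$ of small side $t$. The cubes with $\HH(J_{w_n}\cap Q)>t^{d-1/2}$ have total volume at most $Ct^{1/2}$, and on them we set $V_n=0$. On each other cube we apply Theorem \ref{th:CCS} to $w_n$ with exponent $r$ and set $V_n=\nabla v$. Here $|\omega|\le Ct^{1/2}|Q|$, and \eqref{eq:full} applies. So $\Vert V_n\Vert_{L^r}\le C$, and $V_n=\nabla w_n$ outside a set of measure $Ct^{1/2}$. With $\beta=\frac12(\frac1s-\frac1r)$, H\"older's inequality and \eqref{eq:wn2} give
$$\Vert V_n-\nabla w_n\Vert_{L^s}+\Vert\dist(V_n,\cR_n)\Vert_{L^s}\le Ct^\beta+o(1)\qquad(n\to\infty).$$
Theorem \ref{th:FJM}, applied to $I_0x+\alpha_nv$ on each cube, now yields a field $F_n$ which is constant on the cubes and satisfies $\Vert\nabla w_n-F_n\Vert_{L^s}\le Ct^\beta+o(1)$. For fixed $t$ these fields form a bounded sequence in a finite dimensional space. Since $t$ is arbitrarily small, $(\nabla w_n)_n$ is precompact in $L^s$.

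(III) \emph{The limit.} By \eqref{eq:wn}, \eqref{eq:wn2} and compactness in $SBV$, a subsequence of $w_n$ converges to some $w\in SBV(\Omega_0;\R^d)$ with $\HH(J_w)\le C(d)$. By (II) we may assume $G_n\to\nabla w$ in $L^1$ and a.e. In the linear case $\nabla w$ is skew. In the nonlinear case $\alpha_n\le2\sqrt d$, and we may assume $\alpha_n\to\alpha$. If $\alpha>0$, then $\Id+\alpha\nabla w\in SO(d)$ a.e. If $\alpha=0$, then $\nabla w$ is skew, since $G_n+G_n^T=-\alpha_nG_n^TG_n$. In all cases Theorem \ref{th:CGP}, applied to $w$ or to $x+\alpha w$, shows that $\nabla w$ is constant on the elements of a partition $(Y_i)_i$ with $\sum_i\Per(Y_i;\Omega_0)\le C(d)$.

Choose points $x_i\in Y_i$ such that $G_n(x_i)$ converges to the value of $\nabla w$ on $Y_i$. Set $\tilde S_n=G_n(x_i)\in\cR_n$ on $Y_i$ for $i\le i_0$, and $\tilde S_n=0$ elsewhere. For $i_0$ and then $n$ large we have $\Vert G_n-\tilde S_n\Vert_{L^1}\le\epsilon/3$. For $\xi\in[0,1)^d$ define $S^\xi:E_n\to\cR$ by $S^\xi_z=I_0+\alpha_n\tilde S_n(h(z+\xi))$. The average over $\xi$ of $[R-S^\xi]_{1,E_n}$ is at most $\epsilon\alpha_n/3$. The average of $\cut(S^\xi)$ is at most
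$$h^{-d}\sum\nolimits_{k=1}^d\sum\nolimits_i\int|\chi_{Y_i}(x+he_k)-\chi_{Y_i}(x)|\,dx\le C(d)h^{1-d}=C(d)|E_n|^\gamma,$$
where we integrate over those $x$ for which $x$ and $x+he_k$ lie in $\Omega_0$. For some $\xi$ both quantities are at most three times these bounds. With $K_1=3C(d)$ this is a contradiction.
\end{proof}

\subsection{Step 2: Absorption}

\begin{theorem}\label{th:disc}
Let $K\ge2$. For every configuration on a $K$-regular set $P$ there is a rigid motion $a$ with
$$\Vert R-\nabla a\Vert_{\ell^p(P)}+|P|^{-1/d}\Vert y-a\Vert_{\ell^p(P)}\le\exp(C\log^2K)\Vert f\Vert_{\ell^p(P)}.$$
\end{theorem}

\begin{proof}
Fix $1<r<q<p$. Let $\Lambda_N$ be the smallest constant such that
$$\min\nolimits_{R_*\in\cR}[R-R_*]_{r,E}\le\Lambda_N[f]_{q,E}$$
for all configurations on $K_0$-regular sets $E$ with $|E|\le N$. These sets are connected, so $\Lambda_N\le N<\infty$.

Let $P$ be $K$-regular with $|P|\le N$, and let $Q$ be a lattice cube of side $\ell$. We decompose $P\cap Q$ by Corollary \ref{cor:dec} and apply Lemma \ref{lem:gain} on each piece $E$, with the optimal $R_*$. This defines $S:P\cap Q\to\cR$ with
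$$\cut(S)\le(1+3K_1)|\partial(P\cap Q)|\le CK\ell^{d-1}.$$
With $D=\epsilon\Lambda_N+C_\epsilon+1$, H\"older's inequality gives
$$\sum\nolimits_{z\in P\cap Q}\big(|R_z-S_z|+f(z)\big)\le D\sum\nolimits_E|E|\,[f]_{q,E}\le D\langle f\rangle_Q\,\ell^d.$$
Hence Proposition \ref{prop:rig} applies, with $CK$ in place of $K$.

We first use it for $K=K_0$ and the exponent $r$. The maximal theorem gives $|\{Mf>\lambda\}|\le C\lambda^{-q}\Vert f\Vert_{\ell^q(P)}^q$, and so $[Mf]_{r,P}\le C[f]_{q,P}$ because $r<q$. We conclude that
$$\Lambda_N\le C(\epsilon\Lambda_N+C_\epsilon+1)$$
with $C$ independent of $\epsilon$ and $N$. We fix $\epsilon=1/(2C)$. Then $\Lambda_N$, and with it $D$, is bounded independently of $N$.

Now we use Proposition \ref{prop:rig} for general $K$ and the exponent $p$. As $p>q$, we have $\Vert Mf\Vert_{\ell^p}\le C\Vert f\Vert_{\ell^p}$, and we obtain the estimate for $R-R_*$. Finally, \eqref{eq:edge} and \eqref{eq:poinc}, applied to the components of $y_z-R_*z$, give the estimate for $y-a$ with a suitable $a=R_*\cdot+c$.
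\end{proof}

\section{Proof of the main rigidity result}\label{sec:proof}

For $h>0$ and $z\in\Z^d$ let $Q_z=h(z+[-\frac12,\frac12)^d)$ and $Q_z^*=h(z+(-\frac32,\frac32)^d)$. For $E\subset\Z^d$ let $\hat E=\bigcup_{z\in E}Q_z$.

\begin{lemma}\label{lem:dom}
There are $K_\Omega$, a sequence $h\to0$ and $K_\Omega$-regular sets $V_h$ such that $Q_z^*\subset\Omega$ for all $z\in V_h$, and each compact subset of $\Omega$ lies in $\hat V_h$ for small $h$.
\end{lemma}

\begin{proof}
We exhaust $\Omega$ by connected domains $\Omega'\subset\subset\Omega$ with uniform Lipschitz character and uniform constant in the relative isoperimetric inequality. One may take the images of $\Omega$ under the flow, for short times, of a smooth vector field which is transversal to $\partial\Omega$ and points inwards. For each $\Omega'$ choose $h$ much smaller than $\dist(\Omega',\partial\Omega)$, and let $V=V_h=\{z:|Q_z\cap\Omega'|>0\}$. If $z$ is the inner endpoint of an edge of $\partial V$, then $\overline{Q_z}$ meets $\partial\Omega'$. This gives (R1).

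For $E\subset V$ we have $\Per(\hat E;\Omega')\le h^{d-1}|\partial_VE|$. After possibly replacing $E$ by $V\setminus E$, we get $|\hat E\cap\Omega'|\le Ch^d|\partial_VE|^{1/\gamma}$. By the interior cone condition each $z\in V$ is joined in $V$, by a path of bounded length, to some $z'$ with $Q_{z'}\subset\Omega'$. If $z\in E$, then either $z'\in E$ or this path contains an edge of $\partial_VE$. Thus $|E|\le C|\partial_VE|^{1/\gamma}+C|\partial_VE|\le C|\partial_VE|^{1/\gamma}$, which is (R2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:lin}]
(I) \emph{The partition.} Let $\mu$ be the restriction of $\HH$ to $J$. Fix $\eta=\eta(d,p)\in(0,1)$ so small that in Theorem \ref{th:CCS}, for the cube $Q_z^*$ and the exponent $p$, a jump set of measure at most $\eta h^{d-1}$ leads to $|\omega|\le\frac14h^d$. Let
$$U_h=\{z\in V_h:\mu(Q_z^*)\le\eta h^{d-1}\}.$$
Then $h^{d-1}|V_h\setminus U_h|\le C\mu(\Omega)$. Hence $h^{d-1}|\partial_{V_h}U_h|\le C\mu(\Omega)$ and $|\Omega\setminus\hat U_h|\to0$. Lemma \ref{lem:dec}, with $c\theta$ in place of $\theta$, gives a partition $(P_j^h)_j$ of $U_h$ into $K$-regular sets, $K=C/\theta$, which cuts at most $\frac12\theta\mu(\Omega)h^{1-d}$ edges. We order it by decreasing size. By (R1) for $V_h$,
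\begin{equation}\label{eq:per}
\sum\nolimits_j\Per(\hat P_j^h;\R^d)=h^{d-1}\sum\nolimits_j|\partial P_j^h|\le C(1+\mu(\Omega)).
\end{equation}
The isoperimetric inequality then gives $\sum_{j>k}|\hat P_j^h|\le Ck^{-1/d}(1+\mu(\Omega))$. So along a subsequence $\hat P_j^h\to P_j$ in measure for all $j$, and the sets $P_j$ of positive measure form a Caccioppoli partition of $\Omega$.

Let $\Gamma\subset J$ be compact and let $O\subset\subset\Omega\setminus\Gamma$ be open. For small $h$, a boundary face of $\hat P_j^h$ which meets $O$ either corresponds to a cut edge or is a face of some $Q_z$ with $z\in V_h\setminus U_h$ and $Q_z^*\cap\Gamma=\emptyset$. Consequently,
$$\sum\nolimits_j\Per(P_j;O)\le\liminf_{h\to0}\sum\nolimits_j\Per(\hat P_j^h;O)\le\theta\mu(\Omega)+C\mu(\Omega\setminus\Gamma).$$
We let $O$ increase to $\Omega\setminus\Gamma$ and then choose $\Gamma$ with $\mu(\Omega\setminus\Gamma)\to0$. This proves \eqref{eq:cut}.

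(II) \emph{Discretization of the function.} Let $y$ be as in Theorem \ref{th:main} or, in the linear case, the function $u$ of Theorem \ref{th:lin}. In the linear case put $g_z=|e(y)|$. In the nonlinear case put $g_z=\dist(\nabla y,SO(d))+|\nabla y-F_z|$, where $F_z$ is the mean of $\nabla y$ over $Q_z^*$. For $z\in U_h$ there are a set $\omega_z\subset Q_z^*$ with $|\omega_z|\le\min\{\frac14h^d,Ch\mu(Q_z^*)\}$ and a rigid motion $b_z$ such that
\begin{equation}\label{eq:local}
\Vert\nabla y-\nabla b_z\Vert_{L^p(Q_z^*\setminus\omega_z)}+h^{-1}\Vert y-b_z\Vert_{L^p(Q_z^*\setminus\omega_z)}\le C\Vert g_z\Vert_{L^p(Q_z^*)}.
\end{equation}
In the linear case this follows from Theorem \ref{th:CCS} and the inequalities of Korn and Poincar\'e for $v$. In the nonlinear case we apply Theorem \ref{th:CCS}, \eqref{eq:full} and Poincar\'e's inequality to $y-F_zx$. Then we replace $F_z$ by a nearest rotation, whose distance from $F_z$ is pointwise bounded by $g_z$.

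Fix $j$ and write $P^h=P_j^h$ and $\eps_z=h^{-d/p}\Vert g_z\Vert_{L^p(Q_z^*)}$. For neighbors $z,z'\in P^h$, the set $Q_z\setminus(\omega_z\cup\omega_{z'})$ fills at least half of $Q_z$ and lies, up to a null set, in $Q_z^*\cap Q_{z'}^*$. On such sets the $L^p$-norm of an affine map is comparable to its $L^p$-norm on $Q_z$. So by \eqref{eq:local} the maps $a_z=h^{-1}b_z(h\,\cdot)$ form a configuration on $P^h$ with
$$f(z)=C\sum\nolimits_{z'\in P^h,\ |z'-z|\le1}\eps_{z'}.$$
The set $\bigcup_{z\in P^h}Q_z^*$ converges to $P_j$ in measure, because by \eqref{eq:per} it exceeds $\hat P^h$ by a set of measure $O(h)$. In the nonlinear case, moreover, $\sum_{z\in V_h}\int_{Q_z^*}|\nabla y-F_z|^p\to0$, as is seen by approximating $\nabla y$ in $L^p$ by continuous functions. Therefore
\begin{equation}\label{eq:limsup}
\limsup_{h\to0}h^d\sum\nolimits_{z\in P^h}f(z)^p\le C\int_{P_j}\dist^p(\nabla y,\cR).
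\end{equation}

(III) \emph{Passage to the limit.} Let $a$ be given by Theorem \ref{th:disc}, and let $b^h=h\,a(\cdot/h)$. On $Q_z$ we have $|b_z-b^h|\le Ch\Vert a_z-a\Vert_z$. Put $Y^h=\hat P^h\setminus\bigcup_z\omega_z$. Using \eqref{eq:local} and $h\le|\hat P^h|^{1/d}$ we obtain
$$\Vert\nabla y-\nabla b^h\Vert_{L^p(Y^h)}+|\hat P^h|^{-1/d}\Vert y-b^h\Vert_{L^p(Y^h)}\le\exp(C\log^2\theta)\,h^{d/p}\Vert f\Vert_{\ell^p(P^h)}.$$
As $\sum_z|\omega_z|\le Ch\mu(\Omega)$, we have $Y^h\to P_j$ in measure. The function $y$ is bounded on a subset of $P_j$ of positive measure, so the affine maps $b^h$ are bounded. A subsequence converges to a rigid motion, and Fatou's lemma together with \eqref{eq:limsup} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:FS} and \ref{cor:small}]
We take $J=J_y$. By \cite[Theorem 4.17]{AFP}, $\HH$-a.e.\ point of $\Omega$ either has density one for some $P_j$ or lies in exactly two of the sets $\partial^*P_j$. Hence $\sum_j\Per(P_j;\Omega)\le(2+\theta)\HH(J_y)$, and $J_u\subset J_y\cup\bigcup_j\partial^*P_j$ up to a null set. Corollary \ref{cor:FS} follows with $\theta=\rho/M$ by summing the squares of \eqref{eq:main}. For Corollary \ref{cor:small} let $P_1$ be a largest piece and $\omega=\Omega\setminus P_1$. The perimeter bound follows from \eqref{eq:cut}, and the relative isoperimetric inequality gives $|\omega|^\gamma\le\sum_{j\ge2}|P_j|^\gamma\le C\HH(J_y)$.
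\end{proof}

\section{Optimality of the constant}\label{sec:opt}

We construct a planar joint between two bodies which is very soft, although it is expensive to cut. It consists of pairs of long rigid levers, which are attached to the bodies and to each other by smaller joints of the same kind. The iteration is in the spirit of the laminates in \cite{CFM}. Each generation multiplies the crack length by three, but reduces the energy by a factor comparable to the aspect ratio $m$ of the levers.

Fix an integer $m\ge6$. Let $\ell_k=m^k$, $H_0=1$ and $H_{k+1}=3H_k+2\ell_{k+1}$. Then $H_k\le4\ell_k\le\ell_{k+1}$. We define $1$-Lipschitz functions $\phi_k$ on $[0,H_k]$, vanishing at both endpoints, as follows. Let $\phi_0=0$, and let $\phi_{k+1}'$ be the concatenation of the five functions
$$\phi_k',\quad 1,\quad\phi_k',\quad-1,\quad\phi_k',$$
where the two constants are taken on intervals of length $\ell_{k+1}$. Set
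$$T_k=\{(\xi+\phi_k(t),t):0<\xi<\ell_k,\ 0<t<H_k\}\subset\R^2.$$
The curves $\xi={\rm const}$ are called \emph{fibers}. For an affine map $b$ we put $|b|_k=|\nabla b|+\ell_k^{-1}|b(0)|$.

\begin{lemma}\label{lem:joint}
There is $C_3=C_3(p)$, independent of $m$ and $k$, with the following property. For all infinitesimal rigid motions $a^\pm$ of $\R^2$ there is a piecewise polynomial $u:T_k\to\R^2$ with traces $a^-$ on the bottom and $a^+$ on the top of $T_k$, such that $J_u$ is contained in finitely many arcs of fibers of total length at most $3m(3^k-1)\ell_k$, and
$$\int_{T_k}|e(u)|^p\le C_3^{k+1}m^{-k}\,\ell_k^2\,|a^+-a^-|_k^p.$$
\end{lemma}

\begin{proof}
We may assume $a^-=0$. For $k=0$ take $u(x)=x_2a^+(x)$. Assume that the assertion holds for $k$. The fibers with $\xi\in\ell_k\Z$ divide $T_{k+1}$ into $m$ columns. Each column consists of three translates $z_i+T_k$, $i=0,1,2$, separated by two parallelograms, where
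$$z_1-z_0=(\ell_{k+1},\ell_{k+1}+H_k),\qquad z_2-z_1=(-\ell_{k+1},\ell_{k+1}+H_k).$$
These two vectors have length comparable to $\ell_{k+1}$ and are uniformly linearly independent. Hence there are $\beta_1,\beta_2\in\R$ with $|\beta_i|\le C|a^+|_{k+1}$ and
$$\beta_1(z_1-z_0)^\perp+\beta_2(z_2-z_1)^\perp=a^+(z_2).$$
On the lower parallelogram we set $u=b_1:=\beta_1(\cdot-z_0)^\perp$, and on the upper one $u=b_2:=b_1(z_1)+\beta_2(\cdot-z_1)^\perp$. On the three translates of $T_k$ we use the induction hypothesis for the pairs $(0,b_1)$, $(b_1,b_2)$ and $(b_2,a^+)$. The difference within each pair vanishes at the corresponding point $z_i$. After translating $z_i$ to the origin, its norm $|\cdot|_k$ is therefore at most $C|a^+|_{k+1}$.

The resulting function jumps only along fibers. Since $m\ell_k^2=\ell_{k+1}^2/m$,
$$\int_{T_{k+1}}|e(u)|^p\le3m\,C_3^{k+1}m^{-k}\ell_k^2\,C^p|a^+|^p_{k+1}\le C_3^{k+2}m^{-k-1}\ell_{k+1}^2|a^+|_{k+1}^p$$
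if $C_3\ge3C^p$. Each fiber between two columns has length at most $6\ell_{k+1}$. So the total length of the arcs is at most $3m\cdot3m(3^k-1)\ell_k+6m\ell_{k+1}=3m(3^{k+1}-1)\ell_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:opt}]
Let $k\ge1$, $m=6^k$, $a^-=0$ and $a^+(x)=x^\perp$. We rescale the function of Lemma \ref{lem:joint} to $\ell_k^{-1}u(\ell_k\,\cdot)$. It is defined on a set of width one and height $H\le4$, with rescaled profile $\phi$. We attach unit squares below and above this set and put $u=a^\pm$ there. Then we take the product with $(0,1)^{d-2}$, letting $u$ be independent of the new variables with vanishing new components. This gives a set $D\subset\R^d$ with two unit cubes $D^\pm$ at its ends. We extend $u$ by zero outside $D$. The diameter of $D$ is bounded independently of $k$, so after a fixed dilation and translation of $\Omega$ we may assume $D\subset\subset\Omega$. We have
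\begin{equation}\label{eq:ex}
\HH(J_u)\le C\,18^k,\qquad\Vert e(u)\Vert^p_{L^p(\Omega)}\le C^{k+1}6^{-k^2}.
\end{equation}

Let $c_0>0$ be small. Given a small $\theta$, let $k$ be the largest integer with $18^k\theta\le c_0$. Let $(P_j)_j$ satisfy \eqref{eq:cut} with $J=J_u$, so that the left side of \eqref{eq:cut} is at most $Cc_0$. The open cubes $D^\pm$ do not meet $J_u$. By the relative isoperimetric inequality there are indices $j^\pm$ with $|P_{j^\pm}\cap D^\pm|\ge\frac9{10}$, provided $c_0$ is small.

We claim that $j^+=j^-$. Extend $\phi$ by zero. The shear $\Psi(\xi,t,x')=(\xi+\phi(t),t,x')$ is bi-Lipschitz with an absolute constant and maps the box $B=(0,1)\times(-1,H+1)\times(0,1)^{d-2}$ onto $D$. The set $B\cap\Psi^{-1}(J_u)$ lies in finitely many hyperplanes $\xi={\rm const}$, whose normal has no $t$-component. Hence $\chi=\chi_{P_{j^-}}\circ\Psi$ satisfies $|D_t\chi|(B)\le Cc_0$. The integrals of $\chi$ over $D^+$ and $D^-$ thus differ by at most $Cc_0$, and the claim follows for $c_0$ small.

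So on $P_{j^+}$ the gradient $\nabla u$ takes two values at distance $\sqrt2$, each on a set of measure at least $\frac9{10}$. Therefore $\Vert\nabla u-F\Vert_{L^p(P_{j^+})}\ge c$ for every matrix $F$. As $k\ge c\,|\log\theta|$, the linear assertion follows from \eqref{eq:ex} for small $\theta$.

For the nonlinear assertion let $y=x+su$ with $s>0$. Then $J_y=J_u$ and $\Vert\nabla y-F\Vert_{L^p(P_{j^+})}\ge cs$ for every $F$, whereas
$$\dist(\nabla y,SO(d))\le s|e(u)|+Cs^2\Vert\nabla u\Vert_\infty^2.$$
It suffices to choose $s$ so small that $s\Vert\nabla u\Vert_\infty^2\le6^{-k^2/p}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} {\sc L.~Ambrosio, N.~Fusco, D.~Pallara}. {\em Functions of bounded variation and free discontinuity problems}. Oxford University Press, Oxford 2000.

\bibitem{CP} {\sc L.~A.~Caffarelli, I.~Peral}. {\em On $W^{1,p}$ estimates for elliptic equations in divergence form}. Comm.\ Pure Appl.\ Math.\ {\bf 51} (1998), 1--21.

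\bibitem{CCS} {\sc F.~Cagnetti, A.~Chambolle, L.~Scardia}. {\em Korn and Poincar\'e-Korn inequalities for functions with a small jump set}. Math.\ Ann.\ {\bf 383} (2022), 1179--1216.

\bibitem{Cha} {\sc A.~Chambolle}. {\em An approximation result for special functions with bounded deformation}. J.\ Math.\ Pures Appl.\ {\bf 83} (2004), 929--954.

\bibitem{CCF} {\sc A.~Chambolle, S.~Conti, G.~Francfort}. {\em Korn-Poincar\'e inequalities for functions with a small jump set}. Indiana Univ.\ Math.\ J.\ {\bf 65} (2016), 1373--1399.

\bibitem{CGP} {\sc A.~Chambolle, A.~Giacomini, M.~Ponsiglione}. {\em Piecewise rigidity}. J.\ Funct.\ Anal.\ {\bf 244} (2007), 134--153.

\bibitem{CFM} {\sc S.~Conti, D.~Faraco, F.~Maggi}. {\em A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions}. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 175} (2005), 287--300.

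\bibitem{CFI} {\sc S.~Conti, M.~Focardi, F.~Iurlano}. {\em Integral representation for functionals defined on $SBD^p$ in dimension two}. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 223} (2017), 1337--1374.

\bibitem{CS} {\sc S.~Conti, B.~Schweizer}. {\em Rigidity and Gamma convergence for solid-solid phase transitions with $SO(2)$ invariance}. Comm.\ Pure Appl.\ Math.\ {\bf 59} (2006), 830--868.

\bibitem{DM} {\sc G.~Dal Maso}. {\em Generalised functions of bounded deformation}. J.\ Eur.\ Math.\ Soc.\ {\bf 15} (2013), 1943--1997.

\bibitem{FM} {\sc G.~A.~Francfort, J.-J.~Marigo}. {\em Revisiting brittle fracture as an energy minimization problem}. J.\ Mech.\ Phys.\ Solids {\bf 46} (1998), 1319--1342.

\bibitem{F-lin} {\sc M.~Friedrich}. {\em A derivation of linearized Griffith energies from nonlinear models}. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 225} (2017), 425--467.

\bibitem{F-small} {\sc M.~Friedrich}. {\em A Korn-type inequality in SBD for functions with small jump sets}. Math.\ Models Methods Appl.\ Sci.\ {\bf 27} (2017), 2461--2484.

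\bibitem{F-John} {\sc M.~Friedrich}. {\em On a decomposition of regular domains into John domains with uniform constants}. ESAIM Control Optim.\ Calc.\ Var.\ {\bf 24} (2018), 1541--1583.

\bibitem{F-pw} {\sc M.~Friedrich}. {\em A piecewise Korn inequality in SBD and applications to embedding and density results}. SIAM J.\ Math.\ Anal.\ {\bf 50} (2018), 3842--3918.

\bibitem{F-non} {\sc M.~Friedrich}. {\em Griffith energies as small strain limit of nonlinear models for nonsimple brittle materials}. Math.\ Eng.\ {\bf 2} (2020), 75--100.

\bibitem{FKZ} {\sc M.~Friedrich, L.~Kreutz, K.~Zemas}. {\em Geometric rigidity in variable domains and derivation of linearized models for elastic materials with free surfaces}. arXiv:2107.10808.

\bibitem{FS} {\sc M.~Friedrich, B.~Schmidt}. {\em A quantitative geometric rigidity result in SBD}. arXiv:1503.06821.

\bibitem{FSo} {\sc M.~Friedrich, F.~Solombrino}. {\em Quasistatic crack growth in 2d-linearized elasticity}. Ann.\ Inst.\ H.\ Poincar\'e Anal.\ Non Lin\'eaire {\bf 35} (2018), 27--64.

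\bibitem{FJM} {\sc G.~Friesecke, R.~D.~James, S.~M\"uller}. {\em A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}. Comm.\ Pure Appl.\ Math.\ {\bf 55} (2002), 1461--1506.

\bibitem{Har} {\sc D.~Harutyunyan}. {\em Korn and Poincar\'e-Korn inequalities for thin domains in $GSBD^p$}. arXiv:2609.21261.

\bibitem{KVV} {\sc R.~Kannan, S.~Vempala, A.~Vetta}. {\em On clusterings: good, bad and spectral}. J.\ ACM {\bf 51} (2004), 497--515.

\bibitem{LR} {\sc T.~Leighton, S.~Rao}. {\em Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}. J.\ ACM {\bf 46} (1999), 787--832.

\bibitem{Orn} {\sc D.~Ornstein}. {\em A non-inequality for differential operators in the $L_1$ norm}. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 11} (1962), 40--49.

\end{thebibliography}
\end{document}
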